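\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Qbar}{{\overline{\QQ}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}
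\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\frob}{Frob}

\begin{document}
\title{On the primes at which a Hecke eigenvalue fails to generate
the coefficient field of a newform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a non-CM newform of weight $k\ge2$ and character $\chi$. Koo, Stein
and Wiese showed that $a_p(f)^2/\chi(p)$ generates the field fixed by the inner
twists of $f$ for a set of primes of density~$1$. Using the zero-free half-plane
for Dedekind zeta functions of Cureton and Thorner, we show that there are only
$O(x^{95/96})$ exceptions up to $x$. Under GRH the exponent is $5/6$. The
estimate is uniform in $f$, and it bounds the least generating prime by a
polynomial in the weight and the level. Independently of that half-plane, we
prove that a weight~$2$ newform on $\Gamma_0(N)$ with quadratic coefficient field
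has $a_p(f)\in\ZZ$ for infinitely many $p$. This answers a question of Koo,
Stein and Wiese.
\end{abstract}

\section{Statement of the results}

Our main theorem gives a power saving for the exceptional set in
\cite[Thm.~1]{KSW}, with an exponent that does not depend on the newform. To
state it, we fix a number $\theta\in[\frac12,\frac{31}{32}]$ such that
\begin{equation}\label{qrh}
\zeta_K(s)\ne0\quad\text{for every number field $K$ and }
\operatorname{Re}s>\theta .
\end{equation}
Cureton and Thorner \cite[Thm.~1.1]{CT}, extending work of OpenAI \cite{OAI},
prove that $\theta=31/32$ is admissible. We use this theorem, which is a recent
preprint, as a black box. Any improvement of the constant (see \cite{Liu}) can be
substituted. The generalized Riemann hypothesis (GRH) allows $\theta=1/2$.

\begin{thm}\label{main}
Let $f$ be a non-CM newform of weight $k\ge2$, level $N$ and character $\chi$.
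Let $E_f$ be its coefficient field, $d=[E_f:\QQ]$, and
$F_f=\QQ(a_n(f)^2/\chi(n):(n,N)=1)$. Put
$$\cE_f(x)=\#\left\{p\le x:\ p\nmid N,\
\QQ\left(\frac{a_p(f)^2}{\chi(p)}\right)\ne F_f\right\}.$$
\begin{enumerate}[(a)]
\item For all $x\ge(dk\log3N)^{c}$ we have
$$\cE_f(x)\ll[F_f:\QQ]\;x^{(2+\theta)/3}\,\frac{(\log Nx)^{1/3}}{\log x},$$
where $c$ and the implied constant are absolute. In particular
$\cE_f(x)\ll_f x^{95/96}$, and $\cE_f(x)\ll_f x^{5/6}$ under GRH.
\item If $L\subset F_f$ is a subfield with $[F_f:L]=r\ge2$, then
$$\#\left\{p\le x:\ p\nmid N,\ \frac{a_p(f)^2}{\chi(p)}\in L\right\}
\ll_f x^{1-(1-\theta)\frac{r-1}{2r-1}}.$$
\end{enumerate}
\end{thm}

We recall some facts from \cite[\S1]{KSW}. An inner twist of $f$ is a Dirichlet
character $\epsilon$ together with an automorphism $\sigma_\epsilon$ of $E_f$
such that $\sigma_\epsilon(a_p(f))=\epsilon(p)a_p(f)$ for almost all $p$. The
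$\sigma_\epsilon$ make up $\Gal(E_f/F_f)$. Moreover, $a_p(f)^2/\chi(p)$ always
lies in $\QQ(a_p(f))$. The first corollary is now clear.

\begin{cor}\label{cor1}
If $f$ has no nontrivial inner twist, then $\QQ(a_p(f))=E_f$ for all but
$O_f(x^{95/96})$ primes $p\le x$.
\end{cor}

\begin{cor}
There is an absolute constant $c'$ such that, for every $f$ as in
Theorem~\ref{main}, some prime $p\nmid N$ with $p\le(dk\log 3N)^{c'}$ satisfies
$\QQ(a_p(f)^2/\chi(p))=F_f$. In particular the least such prime is at most
$(kN)^{O(1)}$.
\end{cor}

\begin{proof}
For $x=(dk\log3N)^{c'}$ with $c'$ large, the bound in (a) is smaller than the
number of primes $p\le x$ not dividing $N$. Also
$d\le\dim S_k(\Gamma_1(N))\ll kN^2$.
\end{proof}

\begin{cor}
Suppose that $F_f\ne\QQ$ and let $L$ be any subfield of $E_f$. Then
$$\#\{p\le x:\QQ(a_p(f))=L\}=\delta_L\operatorname{Li}(x)+O_f(x^{95/96}),$$
where $\delta_L$ is the density determined in \cite{KSW}.
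\end{cor}

\begin{proof}
If $p$ is large and is not counted by $\cE_f$, then $F_f\subseteq\QQ(a_p(f))$ and
so $a_p(f)\neq0$. Hence $\QQ(a_p(f))$ is the fixed field of
$\{\sigma_\epsilon:\epsilon(p)=1\}$, which depends only on $p$ modulo a fixed
integer. By \eqref{qrh} for cyclotomic fields, primes in a fixed progression are
counted with error $O(x^\theta\log^2x)$.
\end{proof}

One would like to replace the bound in Corollary~\ref{cor1} by $O_f(1)$. Our
second theorem shows that this is false in general. It gives a positive answer to
\cite[Question~1]{KSW}, and its proof does not use \eqref{qrh}.

\begin{thm}\label{infinite}
Let $f\in S_2(\Gamma_0(N))$ be a newform with $[E_f:\QQ]=2$. Then
$a_p(f)\in\ZZ$ for infinitely many primes $p$.
\end{thm}

For example, the newform of weight $2$ and level $23$ has coefficient field
$\QQ(\sqrt5)$ and no nontrivial inner twist. The list $13,19,23,29,43,\dots$ of
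primes with $a_p(f)\in\ZZ$ is therefore infinite, and it has $O(x^{95/96})$
members up to $x$. For the cubic newform of weight $2$ and level $41$, part (b) of
Theorem~\ref{main} gives the exponent $79/80$, and $4/5$ under GRH.

\medskip

The earlier unconditional bounds known to us save at most a power of $\log x$.
When $N=1$ and $S_k(1)$ is a single Galois orbit, Baba and Murty \cite{BM} showed
that the characteristic polynomial of $T_p$ is reducible for
$O(x/(\log x)^{1+\delta})$ primes $p\le x$; Corollary~\ref{cor1} replaces this by
$O(x^{95/96})$. The method of Serre \cite{Serre} and the effective joint
Sato--Tate law of Thorner \cite{Th} also give logarithmic savings. The density
statement of \cite{KSW} has been extended to Hilbert modular forms in \cite{KS}.
Conditional bounds are known for $k=d=2$. Under GRH, Wang \cite{Wang} obtains the
exponent $11/12$ for the split reductions of an abelian surface with real
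multiplication, and Amri \cite{Amri} bounds the number of $p$ with
$a_p(f)\in\QQ$ under analytic conjectures.

Some power saving for each fixed $f$ is to be expected from \eqref{qrh}, through
Serre's method and the Chebotarev theorem of Frei, Sofos and Widmer \cite{FSW}.
The content of Theorem~\ref{main} lies in the exponents and in the uniformity. The
passage to Borel subgroups and the averaging over the auxiliary prime are ideas of
Murty, Murty and Saradha \cite{MMS}; products of Borel subgroups are used by
Cojocaru and Wang \cite{CW}.

The result closest to Theorem~\ref{infinite} is due to Shankar and Tang \cite{ST}:
an abelian surface with real multiplication has infinitely many reductions that
are not absolutely simple. At such a prime, Frobenius eigenvalues of $f$ and of
its conjugate agree only up to a root of unity. We follow their strategy, which
goes back to Charles \cite{Ch}, of computing heights along Hecke orbits with a
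Borcherds product. We add a choice of special divisors that forces the root of
unity to be $1$, and we prove the local estimates by a short lattice argument.

\section{Group theoretic input}

Let $\ell\ge5$ be a prime and $r\ge2$. For $g\in\PGL_2(\FF_\ell)$ put
$b(g)=\tr(g)^2/\det(g)$. The following lemma is a variant of an argument of Ribet
\cite[\S3]{R75}.

\begin{lem}\label{goursat}
Let $G\subseteq\PGL_2(\FF_\ell)^r$ be a subgroup each of whose $r$ projections
contains $\PSL_2(\FF_\ell)$. Suppose that for all $i\ne j$ there is $g\in G$ with
$b(g_i)\ne b(g_j)$. Then $G\supseteq\PSL_2(\FF_\ell)^r$.
\end{lem}

\begin{proof}
Write $S=\PSL_2(\FF_\ell)$. Suppose first that $r=2$. Let $G_1,G_2$ be the
projections of $G$ and $N_1,N_2$ its intersections with the two factors. Goursat's
lemma gives $G_1/N_1\cong G_2/N_2$. Every nontrivial normal subgroup of $G_i$
contains $S$. So either $G\supseteq S^2$, or both $N_i$ are trivial and $G$ is the
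graph of an isomorphism $G_1\to G_2$. Such an isomorphism is conjugation by an
element of $\PGL_2(\FF_\ell)$. It preserves $b$, so the second case is excluded.

For general $r$, the commutator subgroup $G'\subseteq S^r$ therefore surjects onto
every pair of factors. For $j\ne1$, the kernel of the $j$-th projection of $G'$
surjects onto the first factor. As $S$ is perfect, the iterated commutator of
these $r-1$ kernels is $S\times1\times\dots\times1$. The same argument applies to
the other factors.
\end{proof}

Call $g\in\PGL_2(\FF_\ell)^r$ \emph{balanced} if $b(g_1)=\dots=b(g_r)$ and each
$g_i$ is represented by a matrix with eigenvalues in $\FF_\ell$.

\begin{prop}\label{omega}
The group $\PGL_2(\FF_\ell)^r$ acts on a set $\Omega$ with
$(\ell+1)^r(\ell-1)^{r-1}$ elements in such a way that
\begin{enumerate}[(a)]
\item $\PSL_2(\FF_\ell)^r$ has at most $2^r$ orbits;
\item every balanced element has at least $(\ell-1)^{r-1}$ fixed points.
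\end{enumerate}
\end{prop}

\begin{proof}
Let $B\subset\PGL_2(\FF_\ell)$ be the upper triangular subgroup, and let
$\nu:B\to\FF_\ell^\times$ be the ratio of the diagonal entries. The group
$$H=\{g\in B^r:\nu(g_1)=\dots=\nu(g_r)\}$$
is normal of index $(\ell-1)^{r-1}$ in $B^r$. Take
$\Omega=\PGL_2(\FF_\ell)^r/H$. It has the stated size, and (a) is clear.

On $B$ we have $b=\nu+2+\nu^{-1}$. A matrix with eigenvalues in $\FF_\ell$ can be
made triangular with its eigenvalues in either order. Hence a balanced element is
conjugate to an element of $H$, and every element of $H$ fixes $B^r/H$ pointwise.
\end{proof}

\section{Proof of the upper bound}

For a newform $f$ of weight $k$ and character $\chi$, and for $p$ not dividing the
level, put
$$b_p(f)=\frac{a_p(f)^2}{\chi(p)p^{k-1}}.$$
By the Hecke recursion, the $b_p(f)$ generate $F_f$. We shall deduce
Theorem~\ref{main} from the following statement about several newforms.

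\begin{thm}\label{several}
Let $r\ge2$. Let $f_1,\dots,f_r$ be non-CM newforms with weights $k_i\in[2,k]$,
levels dividing $N$, and coefficient fields of degree at most $d$. Suppose that
for all $i\ne j$ there is a prime $p\nmid N$ with $b_p(f_i)\ne b_p(f_j)$. Put
$\kappa=dk\log3N$. There is a constant $c(r)$ such that for $x\ge\kappa^{c(r)}$,
$$\#\{p\le x:\ p\nmid N,\ b_p(f_1)=\dots=b_p(f_r)\}
\ll_r\frac{x}{\log x}
\left(\frac{\log Nx}{x^{1-\theta}}\right)^{\frac{r-1}{2r-1}}.$$
\end{thm}

We begin with a standard consequence of \eqref{qrh}. For a number field $K$ put
$\Delta_K=[K:\QQ]+\log|\disc K|$. Let $\pi_K(x)$ be the number of prime ideals of
$K$ of residue degree one and norm at most $x$.

\begin{lem}\label{pit}
The following hold for $x,y\ge2$, with absolute constants.
\begin{enumerate}[(a)]
\item $\pi_K(x)\ll(x+x^\theta\Delta_K)/\log x$.
\item $\pi_K(2y)-\pi_K(y)\asymp y/\log y$ if $y^{1/32}/\Delta_K$ is sufficiently
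large.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\ge0$ be a fixed smooth function supported in $[\frac23,3]$, with Mellin
transform $\widetilde W$. The explicit formula reads
$$\sum_{\mathfrak p}\sum_{j\ge1}W(\mathrm N\mathfrak p^j/y)\log\mathrm N\mathfrak p
=\widetilde W(1)y-\sum_\rho\widetilde W(\rho)y^\rho,$$
where $\rho$ runs over the zeros of $\zeta_K$. The trivial zeros contribute
$O([K:\QQ])$. There are $O(\Delta_K\log(|t|+2))$ nontrivial zeros with
$|\operatorname{Im}\rho-t|\le1$ by \cite[Lemma~5.4]{LO}, so by \eqref{qrh} the
nontrivial zeros contribute $O(y^\theta\Delta_K)$. The terms on the left in which
$\mathrm N\mathfrak p^j$ is not prime contribute $O([K:\QQ]\sqrt y)$. Taking for
$W$ a majorant and a nonzero minorant of the indicator function of $(1,2]$ gives
(b). Summing the upper bound over dyadic intervals gives (a).
\end{proof}

We keep the notation of Theorem~\ref{several} and let $E$ be the compositum of the
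$E_{f_i}$, so that $[E:\QQ]\le d^r$. For a prime $\lambda$ of $E$ with residue
field $\FF_\ell$, let
$\rhobar_{i,\lambda}:\Gal(\Qbar/\QQ)\to\GL_2(\FF_\ell)$ be the semisimple residual
representation of $f_i$. For $p\nmid N\ell$ it is unramified at $p$, and
$b(\rhobar_{i,\lambda}(\frob_p))\equiv b_p(f_i)\pmod\lambda$. Let
$G_\lambda\subseteq\PGL_2(\FF_\ell)^r$ be the joint projective image. We call
$\lambda$ \emph{good} if $\ell\ge5$ and $G_\lambda\supseteq\PSL_2(\FF_\ell)^r$.

The next proposition counts the exceptions in Ribet's large image theorem
\cite{R85}. The case analysis is the usual one; compare \cite{BD}.

\begin{prop}\label{image}
All but at most $\kappa^{O_r(1)}$ primes of $E$ of residue degree one are good.
\end{prop}

\begin{proof}
We first choose some auxiliary primes. They are all prime to $N$ and of size at
most $(kN)^{O(1)}$.

(i) By Linnik's theorem there is such a prime $p_0\equiv1\pmod N$. Deligne's bound
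shows that $a_{p_0}(f_i)\ne1+p_0^{k_i-1}$.

(ii) Let $\epsilon$ be a nontrivial quadratic character modulo $8N$. As $f_i$ has
no CM, $\sum_{(n,2N)=1}(1-\epsilon(n))a_n(f_i)q^n$ is a nonzero modular form of
level at most $(2N)^{O(1)}$. By the valence formula it has a nonzero coefficient
with $n\le(kN)^{O(1)}$. Some prime $p$ with $\epsilon(p)=-1$ divides this $n$ to an
odd power, and then $a_p(f_i)\ne0$. It follows that the primes $p\nmid 2N$ with
$p\le(kN)^{O(1)}$ and $a_p(f_i)\neq0$ generate $(\ZZ/8N\ZZ)^\times$ modulo squares.
Let $T_i$ be a set of $O(\log3N)$ of them that still generates.

(iii) Twist the Gelbart--Jacquet adjoint lifts of the $f_i$ by a real Dirichlet
character ramified exactly at the primes dividing $N$. We get distinct cuspidal
representations of $\GL_3$ of analytic conductor $(kN)^{O(1)}$, ramified exactly at
those primes. Brumley \cite{Brumley} shows that two distinct cuspidal
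representations of $\GL_3$ of analytic conductor at most $Q$ differ at a prime
$p\ll Q^{O(1)}$ where both are unramified. So for $i\ne j$ there is a prime
$p_{ij}$ of the required kind with $b_{p_{ij}}(f_i)\ne b_{p_{ij}}(f_j)$.

Discard the $\lambda$ with $\ell\le5k$ or $\ell\mid N$, and those dividing one of
$$p_0\bigl(a_{p_0}(f_i)-1-p_0^{k_i-1}\bigr),\qquad p\,a_p(f_i)\ \ (p\in T_i),\qquad
p_{ij}^k\bigl(b_{p_{ij}}(f_i)-b_{p_{ij}}(f_j)\bigr).$$
These are $O_r(\log3N)$ nonzero integers of $E$, all of whose conjugates have
absolute value at most $(kN)^{O(k)}$. Taking norms, we see that at most
$\kappa^{O_r(1)}$ primes have been discarded. We show that every remaining
$\lambda$ is good.

By theorems of Deligne and Fontaine \cite[Thms.~2.5, 2.6]{Ed}, the characters of
inertia at $\ell$ in $\rhobar_{i,\lambda}$ are either $1,\omega_1^{k_i-1}$ or
$\omega_2^{k_i-1},\omega_2^{\ell(k_i-1)}$, where $\omega_n$ is a fundamental
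character of level $n$. In both cases their ratio has order at least
$(\ell-1)/(k-1)>5$. The prime-to-$\ell$ conductor of $\rhobar_{i,\lambda}$ divides
$N$ by \cite{Ca}.

If $\rhobar_{i,\lambda}$ were reducible over $\overline\FF_\ell$, it would thus be
$\epsilon_1\oplus\epsilon_2\omega_1^{k_i-1}$, with $\omega_1$ the cyclotomic
character and $\epsilon_1,\epsilon_2$ Dirichlet characters modulo $N$. The trace at
$p_0$ excludes this. By Dickson's classification, the projective image therefore
contains $\PSL_2(\FF_\ell)$, or it has order prime to $\ell$ and is dihedral,
$A_4$, $S_4$ or $A_5$. In the latter cases the image of inertia at $\ell$ is cyclic
of order greater than $5$. This rules out $A_4$, $S_4$ and $A_5$. In the dihedral
case it shows that the quadratic character $\epsilon$ belonging to the cyclic
subgroup of index $2$ is unramified at $\ell$, hence defined modulo $8N$. For
$p\in T_i$ with $\epsilon(p)=-1$ we would get $\lambda\mid a_p(f_i)$, which was
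excluded.

So every projection of $G_\lambda$ contains $\PSL_2(\FF_\ell)$. The Frobenius
elements at the $p_{ij}$ allow us to apply Lemma~\ref{goursat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{several}]
Let $\cP$ be the set of primes to be counted, and put
$$y=\left(\frac{x^{1-\theta}}{\log Nx}\right)^{1/(2r-1)}.$$
If $c(r)$ is large enough, then $y$ exceeds any prescribed power of
$\kappa\log x$. Let $\mathcal L$ be the set of good $\lambda$ with
$y<\ell\le2y$. For $\lambda\in\mathcal L$, let $\cP_\lambda$ be the set of
$p\le x$ with $p\nmid N\ell$ whose Frobenius in $G_\lambda$ is balanced.

We first bound $\cP_\lambda$. The orbits of $G_\lambda$ on the set $\Omega$ of
Proposition~\ref{omega} correspond to number fields $K_1,\dots,K_s$ with
$s\le2^r$ and $\sum_j[K_j:\QQ]=|\Omega|$. They lie in a Galois extension of $\QQ$
of degree at most $\ell^{3r}$ that is unramified outside $N\ell$. By
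\cite[Prop.~6]{Serre}, its root discriminant is at most $N\ell^{3r+1}$, and the
same then holds for the $K_j$. Hence
$$\sum_j\Delta_{K_j}\ll_r\ell^{2r-1}\log N\ell\ll_r x^{1-\theta}.$$
The fixed points of $\frob_p$ on $\Omega$ correspond to the primes of degree one
above $p$ in the fields $K_j$. Proposition~\ref{omega}(b) and Lemma~\ref{pit}(a)
give
\begin{equation}\label{plambda}
|\cP_\lambda|\le(\ell-1)^{1-r}\sum_j\pi_{K_j}(x)\ll_r\frac{x}{y^{r-1}\log x}.
\end{equation}

Next we show that every $p\in\cP$ lies in many $\cP_\lambda$. Let $E(p)$ be
obtained from $E$ by adjoining the roots of the $r$ polynomials
$X^2-a_p(f_i)X+\chi_i(p)p^{k_i-1}$, where $\chi_i$ is the character of $f_i$. Then
$[E(p):E]\le2^r$. By the valence formula, $E_{f_i}$ is generated by the $a_n(f_i)$
with $n\le(kN)^{O(1)}$. A field of degree $n$ generated by algebraic integers whose
conjugates are bounded by $T\ge1$ has a $\QQ$-basis of monomials of degree less
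than $n$ in the generators. Its discriminant is then at most $n^nT^{2n^2}$ in
absolute value. Therefore
$$\Delta_E\le\Delta_{E(p)}\le\kappa^{O_r(1)}\log x .$$

Lemma~\ref{pit}(b) thus applies to both fields. For $E$ it gives
$|\mathcal L|\ll y/\log y$. For $E(p)$ it gives $\gg y/\log y$ primes of degree one
with norm in $(y,2y]$. These lie above $\gg_r y/\log y$ primes $\lambda$ of $E$. By
Proposition~\ref{image}, at least half of those $\lambda$ are good and prime to
$p$. For each of them the matrices $\rhobar_{i,\lambda}(\frob_p)$ have eigenvalues
in $\FF_\ell$ and the same value of $b$, so $p\in\cP_\lambda$. We conclude that
$$|\cP|\,\frac y{\log y}\ll_r\sum_{\lambda\in\mathcal L}|\cP_\lambda|
\ll_r\frac y{\log y}\cdot\frac{x}{y^{r-1}\log x}$$
by \eqref{plambda}, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Extend each embedding $\sigma:F_f\to\CC$ to $E_f$. The conjugate $f^\sigma$ is a
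non-CM newform of weight $k$ and level $N$, with $b_p(f^\sigma)=\sigma(b_p(f))$. As
the $b_p(f)$ generate $F_f$, conjugates belonging to distinct embeddings of $F_f$
satisfy the hypothesis of Theorem~\ref{several}.

If $b_p(f)$ does not generate $F_f$, then $b_p(f)=b_p(f^\sigma)$ for some
$\sigma\ne\mathrm{id}$. Summing Theorem~\ref{several} over the pairs
$(f,f^\sigma)$ gives (a). For (b), apply it to the $r$ conjugates for which
$\sigma$ is the identity on $L$.
\end{proof}

\section{Infinitely many rational eigenvalues}

This section proves Theorem~\ref{infinite}; its notation is independent of the last
two sections. If $f$ has CM or a nontrivial inner twist, then $a_p(f)\in\ZZ$ for a
positive proportion of primes. We exclude these cases.

Let $F=E_f$, a real quadratic field, with ring of integers $\OO$ and conjugation
$a\mapsto a'$. By \cite{R80}, the abelian surface attached to $f$ has geometric
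endomorphism algebra $F$. We choose $A/\QQ$ in its isogeny class with endomorphism
ring $\OO$, and we fix a polarization $\eta$ defined over $\QQ$. We view
N\'eron--Severi classes as symmetric homomorphisms to the dual surface, and we write
$Q(v)=-\frac12\,v\cdot v$.

The lattice $P=\NS(A_{\Qbar})$ is an $\OO$-submodule of $\eta F$, and its elements
are defined over $\QQ$. It is even, and $(\eta a)^2=\eta^2aa'$. Hence
$D=|P^\vee/P|$ is the discriminant of an order of $F$, so that
$D\notin\{1,2,3,4,9\}$. As $P^\vee/P$ is generated by two elements, it is killed
neither by $2$ nor by $3$. We fix $\gamma\in F$ such that
\begin{equation}\label{glue}
\eta\gamma\in P^\vee\text{ has order at least $4$ modulo }P .
\end{equation}

Let $B$ be an abelian surface with an action of $\OO$ and an $\OO$-linear
polarization $\eta_B$. A class $\xi$ in $\NS(B)$, or in $H^2(B(\CC),\ZZ)$, has
\emph{type $m$} if $\xi^\perp=\xi-\eta_B\gamma$ is orthogonal to $\eta_BF$ and
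$Q(\xi^\perp)=m$.

Let $\cQ$ be the set of primes $q\nmid6ND\deg\eta$ of the form $q=\varpi\varpi'$
with $\varpi\in\OO$ totally positive. It has positive density. We fix $\varpi$ for
each $q$, and $C$ will run over the $q+1$ subgroups of order $q$ of $A[\varpi]$. Let
$\psi_C:A\to B_C=A/C$ be the quotient map. The ring $\OO$ acts on $B_C$, and
$\eta\varpi=\psi_C^*\eta_C$ for a polarization $\eta_C$ of the same degree as
$\eta$. The map $\psi_C^*$ multiplies $Q$ by $q$.

\begin{lem}\label{rational}
Let $p\nmid6ND$. If the geometric reduction of some $B_C$ at a place above $p$ has a
class of some type $m$, then $a_p(f)\in\ZZ$.
\end{lem}

\begin{proof}
Let $\bar A$ be the reduction of $A$ over $\overline\FF_p$, and let $V$ be the
orthogonal complement of $P$ in $\NS(\bar A)\otimes\QQ$. Pulling back the given
class, we obtain
$$\eta\varpi\gamma+v\in\NS(\bar A)\quad\text{with }v\in V.$$
Frobenius acts on $\NS(\bar A)$ as an isometry $\varphi$ of finite order that is
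trivial on $P$. Write $a=a_p(f)$. Let $\alpha,\beta$ be the roots of $X^2-aX+p$ and
$\alpha',\beta'$ those of $X^2-a'X+p$. The Frobenius eigenvalues on the complement
of $P$ in $H^2(\bar A,\QQ_\ell(1))$ are
$$\alpha\alpha'/p,\quad\alpha\beta'/p,\quad\beta\alpha'/p,\quad\beta\beta'/p.$$
Suppose that $a\ne a'$. Then none of them equals $1$.

If $\dim V\ge3$, three of these numbers are roots of unity, and hence so is
$\alpha/\beta$. Then $a^2/p$ is integral. As $p$ is unramified in $F$, we get
$a/p\in\OO$. Both conjugates of $a/p$ have absolute value at most $2/\sqrt p<1$, so
$a=0$, contrary to $a\neq a'$.

Thus $\dim V\le2$, and $\Phi(\varphi)$ kills $V$ for one of the polynomials
$\Phi=X+1$, $X^2+1$, $X^2\pm X+1$. Applying $\Phi(\varphi)$ to our class gives
$\Phi(1)\eta\varpi\gamma\in\NS(\bar A)$. So the element
$D\Phi(1)\eta\varpi\gamma$ of $P$ kills $\bar A[D]\cong A[D]$, which means that
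$\Phi(1)\eta\varpi\gamma\in P$. Since $\varpi$ is prime to $D$ and
$1\le\Phi(1)\le3$, this contradicts \eqref{glue}.
\end{proof}

Let $S$ consist of $\infty$ and of those primes $p$ of potentially good reduction of
$A$ for which $p\mid6ND$ or $a_p(f)\in\ZZ$. \emph{We assume from now on that $S$ is
finite}, and we shall reach a contradiction.

We attach a lattice to each $p\in S$. For finite $p$, choose a finite extension
$K_p$ of the completed maximal unramified extension of $\QQ_p$ over which $A$ has
good reduction. Let $H_p(\cdot)$ denote the N\'eron--Severi group of the special
fibre. For $p=\infty$, put $K_p=\CC$, $\QQ_p=\RR$ and $H_p(\cdot)=H^2(\cdot,\ZZ)$.
Let $\Lambda_p$ be the projection of $H_p(A)$ to the orthogonal complement of $P$.
It has rank at most $4$, and $D\Lambda_p\subseteq H_p(A)$. Fix a Euclidean norm
$\|\cdot\|$ on $\Lambda_p\otimes\RR$ and a nonzero invariant $2$-form $\omega$ on
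$A$, and define
$$\phi_p:\Lambda_p\otimes\QQ_p\to K_p,\qquad\phi_p(v)=v\cdot\omega .$$
For finite $p$ the product is taken in $H^2_{\rm dR}(A/K_p)$, by means of the
crystalline Chern class and the comparison isomorphism of \cite{BO}. By the Hodge
index theorem, $Q$ is positive definite on $\Lambda_p$ for finite $p$, and on
$\ker\phi_\infty$. So for $v\in\Lambda_p$,
\begin{equation}\label{norm}
\|v\|^2\ll Q(v)\quad(p<\infty),\qquad
\|v\|^2\ll|Q(v)|+|\phi_\infty(v)|^2\quad(p=\infty).
\end{equation}
The next lemma plays the role of the rank bound for special endomorphisms in
\cite{ST}.

\begin{lem}\label{kernel}
The map $\phi_p$ is injective on $\Lambda_p$, and $\dim_{\QQ_p}\ker\phi_p\le2$.
\end{lem}

\begin{proof}
If $v\in\Lambda_p$ and $\phi_p(v)=0$, then a multiple of $v$ is a divisor class in
characteristic $0$. This is the Lefschetz theorem for $p=\infty$, and
\cite[Thm.~3.8]{BO} for finite $p$. So $v\in P\otimes\QQ$, and $v=0$.

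The kernel of $\phi_\infty$ is the space of real $(1,1)$-classes orthogonal to $P$,
which has dimension $2$. Let $p$ be finite, and let $H'$ be the $4$-dimensional
complement of $P$ in the isocrystal $H^2_{\rm cris}[1/p]$. The kernel spans a
sub-isocrystal $U\subseteq H'$ of slope $1$. It has the same dimension as the
kernel, because $Q$ is nondegenerate on $\Lambda_p$. If $\dim U\ge3$, then the
complement $U^\perp$ of $U$ in $H'$ is a line with $U^\perp\otimes K_p=K_p\omega$.
This line is isotropic, so it lies in $U$ and has slope $1$. But its Hodge number is
$2$, which contradicts the weak admissibility of $H^2_{\rm cris}[1/p]$.
\end{proof}

Let $p\in S$ and $q\in\cQ\setminus S$. After fixing an embedding of $\Qbar$ in an
algebraic closure of $K_p$, all the groups $C$ lie in $A(K_p)$. We say that
$v\in\Lambda_p$ \emph{comes from $C$ with type $m$} if $v=\psi_C^*\xi^\perp$ for some
$\xi\in H_p(B_C)$ of type $m$. In that case $Q(v)=qm$.

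\begin{lem}\label{unique}
If $\ord_qQ(v)=1$, then $v$ comes from at most one $C$.
\end{lem}

\begin{proof}
The number $\gamma$ is $q$-integral, since $q\nmid D\deg\eta$. So if $v$ comes from
$C$, it defines an alternating form on $T_qA=T_\varpi A\oplus T_{\varpi'}A$ whose
reduction modulo $q$ has $C$ in its radical. Orthogonality to $P$ says that both
summands are isotropic. Modulo $q$ we thus get a pairing between $A[\varpi]$ and
$A[\varpi']$. It is nonzero because $\ord_qQ(v)=1$, so its left kernel is exactly
$C$.
\end{proof}

We now choose the special divisors. Let $Y/\QQ$ be the component through $(A,\eta)$
of the coarse moduli space of polarized abelian surfaces with $\OO$-action, and let
$X$ be its Baily--Borel compactification. Every $(B_C,\eta_C)$ lies on $Y$. Indeed,
the $F$-valued alternating forms given by $\eta$ on $H_1(A,\ZZ)$ and by $\eta_C$ on
$H_1(B_C,\ZZ)$ have the same ideal of values, and this ideal classifies alternating
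$\OO$-lattices of rank $2$.

Let $L$ be the complement of $P$ in the unimodular lattice $H^2(A(\CC),\ZZ)$. With
the form $Q$ it is even, of signature $(2,2)$ and determinant $D$. The surface
$Y(\CC)$ is the quotient of the symmetric domain of $L$ by
$\SL_\OO(H_1(A,\ZZ))$. This group acts trivially on $P$, hence on $L^\vee/L$. The
vectors $v\in L^\vee$ for which $\eta\gamma+v$ is integral form a coset $\mu$ of
$L$. For $m>0$, the support $Z(m)$ of the special divisor $Z(m,\mu)$ is therefore
the locus of surfaces having a N\'eron--Severi class of type $m$. It is defined over
$\QQ$. It contains no $B_C$, as these have Picard number $2$.

Choose inductively primes $\ell_1,\ell_2,\dots$ inert in $F$ and prime to $2D$, and
positive values $m_1,m_2,\dots$ of $Q$ on $\mu$, such that
$$\ord_{\ell_i}m_i=1,\qquad\ord_{\ell_i}m_j=0\ \ (j<i),$$
and such that $\ord_pm_i$ is independent of $i$ for every $p\mid2D$. This is
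possible because, once $\ell_i$ is chosen, the requirements on $m_i$ can be met by
congruence conditions on a vector of $\mu$, and every congruence class meets the
cone $Q>0$. No ratio $m_i/m_j$ with $i\ne j$ is a square.

Over $\QQ_{\ell_i}$, the space spanned by $L$ is the sum of a hyperbolic plane and an
anisotropic plane whose nonzero values have even valuation. By Witt cancellation,
the complement in $L\otimes\QQ$ of a vector with $Q=m_i$ is anisotropic. As $H^2$ is
split of dimension $6$, it follows that $\eta_BF+\QQ\xi$ is an anisotropic ternary
space whenever $B\in Y(\CC)$ has a N\'eron--Severi class $\xi$ of type $m_i$. Its
even Clifford algebra is a quaternion division algebra acting on $B$ up to isogeny.
Hence $Z(m_i)$ is a complete curve, and the surfaces on it have potentially good
reduction everywhere.

For a finite set $R\subset\{m_1,m_2,\dots\}$ put
$$t_p(C,R)=\max_v\log^+\frac1{|\phi_p(v)|}\quad(p<\infty),\qquad
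t_\infty(C,R)=\max_v\log^+\frac{\sqrt q}{|\phi_\infty(v)|}.$$
Here $v$ runs over the vectors coming from $C$ with type in $R$, the absolute value
is that of $K_p$, and an empty maximum is $0$. By \eqref{norm}, a vector giving a
positive value has $\|v\|\ll_R\sqrt q$, so the maxima exist.

\begin{prop}\label{height}
Every infinite subset of $\{m_1,m_2,\dots\}$ contains a finite set $R$ such that
$$\sum_{p\in S}\sum_Ct_p(C,R)\gg q\log q\quad\text{for all large }q\in\cQ.$$
\end{prop}

\begin{proof}
All constants below are independent of $q$ and $C$.

\emph{An ample divisor.} Bruinier \cite[Thm.~1.1]{Bruinier} proves the following for
an even lattice $L$ of signature $(n,2)$ with $n\ge2$. Given infinitely many pairs
$(m,\mu)$, with $m>0$ represented by $\mu$ and with $\ord_pm$ bounded above for
$p\mid2|L^\vee/L|$, there is a Borcherds product of nonzero weight whose divisor is
supported on the corresponding $Z(m,\mu)$. Taking a suitable positive or negative
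power, we get an ample Cartier divisor on $X$ supported on
$Z=\bigcup_{m\in R}Z(m)$, for some finite subset $R$ of the given set.

Let $h\ge1$ be a Weil height for this ample divisor. As $Z$ avoids the cusps, some
multiple of $Z$ is Cartier and exceeds the ample divisor. Let $\lambda_p$, for
$p\le\infty$, be local Weil functions for that multiple. The family $(B_C)_C$ is
Galois stable and avoids $Z$, so
\begin{equation}\label{weil}
\sum_Ch(B_C)\le\sum_{p\le\infty}\sum_C\lambda_p(B_C)+O(q).
\end{equation}

\emph{The global height.} The stable Faltings height satisfies Autissier's formula
\cite{Au}
$$\sum_Ch_{\rm Fal}(B_C)=(q+1)h_{\rm Fal}(A)+\frac{q-1}2\log q .$$
We recall the reason. By the isogeny formula of \cite{Fa}, the difference
$h_{\rm Fal}(B_C)-h_{\rm Fal}(A)$ is $\frac12\log q$ minus the normalized
logarithmic size of the module of invariant differentials of the closure of $C$. At
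a place above $q$, the formal group of $A[\varpi^\infty]$ has dimension one, with a
parameter $z$. The module is cyclic with annihilator generated by $\prod z(u)$, the
product being over the nonzero points $u\in C$ of the formal group. As $C$ varies,
these $z(u)$ run through the nonzero roots of $[q](z)$. Their product is $q$ up to a
unit, and the formula follows. Since $h_{\rm Fal}\le O(h)$ on $Y$ by Faltings's
comparison of heights, the left side of \eqref{weil} is $\gg q\log q$.

It remains to find constants $c_p$, almost all zero, such that
\begin{equation}\label{local}
\lambda_p(B_C)\le c_p\bigl(1+t_p(C,R)\bigr)\ \ (p\in S),\qquad
\lambda_p(B_C)\le c_p\ \ (p\notin S).
\end{equation}

\emph{The infinite place.} The function $\lambda_\infty$ is bounded outside a
neighbourhood of $Z$. Such a neighbourhood is covered by a compact subset of the
symmetric domain, which meets only finitely many of the hyperplanes lying over $Z$.
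Therefore
$$\lambda_\infty(B)\le O\Bigl(1+\max_\xi\log^+|\xi^\perp\cdot\omega_B|^{-1}\Bigr),$$
where $\xi\in H^2(B(\CC),\ZZ)$ has type in $R$, and $\omega_B$ is a holomorphic
$2$-form with $\omega_B\cdot\bar\omega_B=\omega\cdot\bar\omega$. For $B=B_C$, the
form $\psi_C^*\omega_B$ is $\sqrt q\,\omega$ up to a factor of modulus $1$. So
$|\phi_\infty(\psi_C^*\xi^\perp)|=\sqrt q\,|\xi^\perp\cdot\omega_B|$, which gives
\eqref{local}.

\emph{The finite places.} We treat the primes $p\nmid n$, for $n=3$ and for $n=4$ in
turn. Abelian surfaces with $\OO$-action, an $\OO$-linear polarization of degree
$\deg\eta$ and a level $n$ structure have a quasi-projective fine moduli scheme over
$\ZZ[1/n]$. Let $\cY$ be the closure of the part of its generic fibre lying over
$Y$. Choose a projective compactification $\cX$ of $\cY$ over $\ZZ[1/n]$ such that
the finite map $\cY_\QQ\to Y$ extends to $\cX_\QQ\to X$. The preimage of $Z$ lies in
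$\cY_\QQ$. Let $\cZ$ be its reduced closure in $\cX$. Potentially good reduction
along $Z$ implies $\cZ\subset\cY$.

Give $B_C$ a level structure, and let $x$ be the resulting point of $\cX$ over the
integers of $\Qbar_p$. Let $i_p=-\log|a|$, where $a$ generates the pullback by $x$
of the ideal of $\cZ$. By functoriality of Weil functions,
$\lambda_p(B_C)\le O(i_p)+c_p'$, with $c'_p=0$ for almost all $p$.

Let $\cW\to\cY$ be the scheme of symmetric homomorphisms $\xi$, from the universal
surface to its dual, with type in $R$. The type fixes $\xi\cdot\xi$ and
$\xi\cdot\eta_B$, so $\cW\to\cY$ is finite and unramified. Its image contains $\cZ$.
If $i_p>0$, then $B_C$ has potentially good reduction, and the reduction has a class
with type in $R$. Lemma~\ref{rational} gives $p\in S$. This proves \eqref{local} for
$p\notin S$.

Let $p\in S$ be finite and $i_p>0$. Then $x$ is defined over the strictly henselian
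ring $\OO_{K_p}$, and $x^*\cW$ is a disjoint union of a bounded number of closed
subschemes of $\operatorname{Spec}\OO_{K_p}$. The product of their ideals is
contained in $(a)$, because the Fitting ideal of $\OO_\cW$ over $\OO_\cY$ vanishes on
the reduced scheme $\cZ$. So some $\xi$ with type in $R$ lifts from the special fibre
to $B_C$ modulo $p^j$, where $i_p\ll j+1$. Then $\psi_C^*\xi$ lifts to $A$ modulo
$p^j$, and twice this class comes from a line bundle modulo $p^j$. The crystalline
Chern class of that bundle reduces modulo $p^j$ to its de Rham Chern class, which
lies in $\mathrm{Fil}^1$ and is orthogonal to $\omega$. As $P\cdot\omega=0$, we
obtain $|\phi_p(\psi_C^*\xi^\perp)|\ll p^{-j}$. This completes the proof of
\eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{infinite}]
Put $s=2|S|+1$. Proposition~\ref{height} provides pairwise disjoint finite sets
$R_1,\dots,R_s$ and $c>0$ such that
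\begin{equation}\label{big}
\sum_{p\in S}\sum_Ct_p(C,R_i)\ge c\,q\log q\qquad(1\le i\le s)
\end{equation}
for all large $q\in\cQ$. Let $M$ be large, and consider the $\gg M/\log M$ primes
$q\in\cQ\cap[M,2M]$. Each $m\in\bigcup R_i$ is a unit at all of them. Call
$v\in\Lambda_p$ \emph{short} if $\|v\|\le c_1\sqrt M$, where the constant $c_1$ is so
large that every vector realizing a positive $t_p(C,R_i)$ is short. Call $v$
\emph{deep} if it is short and $|\phi_p(v)|\le M^{-10}$.

\emph{Step 1. For all but $o(M/\log M)$ of these $q$, and for each $i$, some
$\Lambda_p$ contains a deep vector with $Q(v)\in qR_i$.}

Fix $0<\delta\le\frac12$ with $\delta|S|\le c/4$. Suppose that there is no such
vector for $q$ and $i$. Then every term of \eqref{big} is at most $11\log M$. The
terms that are at most $\delta\log M$ contribute at most $\frac c2q\log q$. So
$\gg M$ terms exceed $\delta\log M$. By Lemma~\ref{unique}, they give $\gg M$
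distinct pairs $(p,v)$ with $v$ short, $Q(v)\in qR_i$ and
\begin{equation}\label{small}
|\phi_p(v)|\le M^{-\delta}\quad(p<\infty),\qquad
|\phi_p(v)|\le2M^{1/2-\delta}\quad(p=\infty).
\end{equation}
Different $q$ give different pairs.

On the other hand, only $O(M^{2-\delta})$ short vectors satisfy \eqref{small}. To see
this, fix a basis of $\Lambda_p$. There are $O(M^{3/2})$ choices for all coordinates
but the first. As $\phi_p$ does not vanish on the first basis vector, \eqref{small}
confines the first coordinate to a residue class with modulus $\gg M^\delta$, or to
an interval of length $O(M^{1/2-\delta})$. This leaves $O(M^{1/2-\delta})$ choices.
So the claim fails for only $O(M^{1-\delta})$ primes $q$.

\emph{Step 2. The deep vectors of $\Lambda_p$ generate a lattice $\Pi_p$ of rank at
most $2$.}

In $\Lambda_p\otimes\QQ_p$, a deep vector lies within $O(M^{-10})$ of $\ker\phi_p$,
which has dimension at most $2$ by Lemma~\ref{kernel}. For three deep vectors, the
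coordinates of $v_1\wedge v_2\wedge v_3$ are therefore integers of size
$O(M^{3/2})$ whose absolute value in $\QQ_p$ is $O(M^{-9})$. They must vanish.

\emph{Step 3. The contradiction.}

Let $q$ be as in Step~1. Since $s>2|S|$, there are $p\in S$ and three deep vectors
$v_1,v_2,v_3\in\Pi_p$ for which the numbers $Q(v_j)/q$ are distinct members of
$\bigcup R_i$. Their ratios are not squares, so no two of the $v_j$ are proportional,
and $\Pi_p$ has rank $2$. There are more than $|S|$ such primes $q$, so we may choose
$q$ such that another one, $\tilde q$, has the same $p$.

The form $Q$ takes a value $\tilde qm$ on $\Pi_p$, so it does not vanish identically
on the plane $\Pi_p/q\Pi_p$. This plane thus has at most two isotropic lines. Since
$\ord_qQ(v_j)=1$, each $v_j$ spans one of them, and we may assume that $v_1$ and
$v_2$ span the same line. The index $e=[\Pi_p:\ZZ v_1+\ZZ v_2]$ is then divisible by
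$q$, and
$$\operatorname{covol}(\Pi_p)\le\|v_1\|\,\|v_2\|/q\ll1 .$$
By Minkowski's theorem there is $0\ne u\in\Pi_p$ with $\|u\|\ll1$. Rank $2$
sublattices of $\Lambda_p$ have covolume $\gg1$. So $e\ll M$, and Cramer's rule gives
$eu=n_1v_1+n_2v_2$ with integers $n_1,n_2=O(\sqrt M)$. It follows that
$|\phi_p(u)|\ll M^{-9}$.

But $(p,u)$ belongs to a finite set independent of $M$, and $\phi_p(u)\ne0$ by
Lemma~\ref{kernel}. For large $M$ this is impossible. Hence $S$ is infinite.
\end{proof}

\section{The size of the exceptional set: questions}

Our results do not determine the order of magnitude of $\cE_f(x)$. For a non-CM
newform with $k=d=2$ and no nontrivial inner twist, V.~K.~Murty
\cite[Conj.~3.4]{Mu} predicts $\cE_f(x)\sim c_f\sqrt x/\log x$; see \cite{VH} for a
heuristic model. We have shown only that $\cE_f(x)$ is unbounded and is
$O(x^{(2+\theta)/3})$. Even under GRH, the exponents in Theorem~\ref{main} stay above
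$3/4$.

\begin{question}
Does GRH imply $\cE_f(x)\ll_{f,\varepsilon}x^{1/2+\varepsilon}$?
\end{question}

The tables in \cite{KSW} show very few exceptions in higher weight or degree when
there is no inner twist. Our methods cannot prove finiteness in any such case.

\begin{question}
Is there a non-CM newform with $F_f\ne\QQ$ for which $\cE_f(x)$ is bounded?
\end{question}

\begin{thebibliography}{MMS88}

\bibitem[Am26]{Amri} M.~A. Amri, \emph{Effective Chebotarev--Sato--Tate distribution
for abelian varieties with applications}, arXiv:2610.36464.

\bibitem[Au05]{Au} P. Autissier, \emph{Hauteur moyenne de vari\'et\'es ab\'eliennes
isog\`enes}, Manuscripta Math. 117 (2005).

\bibitem[BM03]{BM} S. Baba and M.~R. Murty, \emph{Irreducibility of Hecke
polynomials}, Math. Res. Lett. 10 (2003).

\bibitem[BO83]{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham
cohomology.~I}, Invent. Math. 72 (1983).

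\bibitem[BD14]{BD} N. Billerey and L. Dieulefait, \emph{Explicit large image theorems
for modular forms}, J. London Math. Soc. 89 (2014).

\bibitem[Br17]{Bruinier} J.~H. Bruinier, \emph{Borcherds products with prescribed
divisor}, Bull. London Math. Soc. 49 (2017).

\bibitem[Br06]{Brumley} F. Brumley, \emph{Effective multiplicity one on $\GL_n$ and
narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. 128
(2006).

\bibitem[Ca89]{Ca} H. Carayol, \emph{Sur les repr\'esentations galoisiennes modulo
$\ell$ attach\'ees aux formes modulaires}, Duke Math. J. 59 (1989).

\bibitem[Ch18]{Ch} F. Charles, \emph{Exceptional isogenies between reductions of
pairs of elliptic curves}, Duke Math. J. 167 (2018).

\bibitem[CW22]{CW} A.~C. Cojocaru and T. Wang, \emph{Bounds for the distribution of
the Frobenius traces associated to products of non-CM elliptic curves},
arXiv:2205.15192.

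\bibitem[CT26]{CT} Cureton and Thorner, \emph{A quasi-Riemann hypothesis for Dedekind
zeta functions}, preprint, hexagon:2610.00200v2 (2026).

\bibitem[Ed92]{Ed} B. Edixhoven, \emph{The weight in Serre's conjectures on modular
forms}, Invent. Math. 109 (1992).

\bibitem[Fa83]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche
Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem[FSW26]{FSW} C. Frei, E. Sofos and M. Widmer, \emph{Some applications of the
quasi-Riemann hypothesis to class groups and small generators of number fields},
arXiv:2610.18491.

\bibitem[KSW08]{KSW} K.~T.-L. Koo, W. Stein and G. Wiese, \emph{On the generation of
the coefficient field of a newform by a single Hecke eigenvalue}, J. Th\'eor. Nombres
Bordeaux 20 (2008), 373--384. Numbering as in arXiv:0711.3405.

\bibitem[KS26]{KS} N. Kumar and D. Shit, \emph{On generation of the coefficient field
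of a primitive HMF by a single Fourier coefficient: an application of
Nekov\'a\v{r}'s theorem}, arXiv:2611.26934.

\bibitem[LO77]{LO} J.~C. Lagarias and A.~M. Odlyzko, \emph{Effective versions of the
Chebotarev density theorem}, in: Algebraic Number Fields, Academic Press, 1977.

\bibitem[Li26]{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over
number fields and quasi-Riemann hypothesis}, arXiv:2610.26835.

\bibitem[MMS88]{MMS} M.~R. Murty, V.~K. Murty and N. Saradha, \emph{Modular forms and
the Chebotarev density theorem}, Amer. J. Math. 110 (1988).

\bibitem[Mu99]{Mu} V.~K. Murty, \emph{Frobenius distributions and Galois
representations}, Proc. Sympos. Pure Math. 66, Part 1 (1999).

\bibitem[OAI26]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free
half-plane $\operatorname{Re}s>7/8$}, preprint, September 2026.

\bibitem[R75]{R75} K.~A. Ribet, \emph{On $\ell$-adic representations attached to
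modular forms}, Invent. Math. 28 (1975).

\bibitem[R80]{R80} K.~A. Ribet, \emph{Twists of modular forms and endomorphisms of
abelian varieties}, Math. Ann. 253 (1980).

\bibitem[R85]{R85} K.~A. Ribet, \emph{On $\ell$-adic representations attached to
modular forms.~II}, Glasgow Math. J. 27 (1985).

\bibitem[S81]{Serre} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981).

\bibitem[ST20]{ST} A.~N. Shankar and Y. Tang, \emph{Exceptional splitting of
reductions of abelian surfaces}, Duke Math. J. 169 (2020).

\bibitem[Th20]{Th} J. Thorner, \emph{Effective forms of the Sato--Tate conjecture},
arXiv:2002.10450.

\bibitem[VH15]{VH} J. Van Hirtum, \emph{On the distribution of Frobenius of weight 2
eigenforms with quadratic coefficient field}, arXiv:1508.07206.

\bibitem[Wa22]{Wang} T. Wang, \emph{Distribution of primes of split reductions for
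abelian surfaces}, arXiv:2205.15199.

\end{thebibliography}
\end{document}
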